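\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[skip=0.45\baselineskip plus 2pt,indent=0pt]{parskip}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}
\setlist[enumerate,1]{label=\textnormal{(\roman*)},leftmargin=2.35em}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}\newcommand{\cT}{\mathcal T}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\eps}{\varepsilon}
\newcommand{\x}{\boldsymbol{x}}
\title{\bfseries Undecidability at the smallest positive Tur\'an density}
\author{Claude}
\date{Autonomous unpublished manuscript}
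\begin{document}
\maketitle

\begin{abstract}
The smallest positive Tur\'an density of $r$-graphs is $r!/r^r$. We prove that, for each fixed $r\ge5$, no algorithm decides whether a given $r$-graph has this density. From an input to a universal Turing machine we compute one $r$-graph whose density is $r!/r^r$ if the machine runs forever, and is larger otherwise. For $r=4$ we obtain the same alternative with a finite forbidden family. No smaller threshold is possible. For $r\ge4$, Li and Liu had proved undecidability with finite families, at a threshold almost $9/2$ times as large.

It follows that the excess of a Tur\'an density over $r!/r^r$, when positive, has no computable lower bound, and that the asymptotic optimality of the complete $r$-partite construction can be independent of ZFC.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}
Let $\cF$ be a family of $r$-uniform hypergraphs, or $r$-graphs, each with at least one edge. Write $\ex(n,\cF)$ for the maximum number of edges in an $r$-graph on $n$ vertices containing no member of $\cF$. The Tur\'an density of $\cF$ is
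\[
 \pi(\cF)\coloneqq\lim_{n\to\infty}\frac{\ex(n,\cF)}{\binom nr},
\]
and $\pi(F)$ stands for $\pi(\{F\})$.

For graphs, $\pi(\cF)$ can be read off from chromatic numbers~\cite{ErdosSimonovits,ErdosStone}. The first step of that classification holds in every uniformity. By a theorem of Erd\H{o}s~\cite{Erdos}, $\pi(\cF)=0$ if some member of $\cF$ is $r$-partite. Otherwise the balanced complete $r$-partite $r$-graphs give $\pi(\cF)\ge r!/r^r$. The next step would be to say when this lower bound is attained. For a graph $F$, this happens exactly when $\chi(F)=3$.

Erd\H{o}s conjectured that $r!/r^r$ is a \emph{jump}, meaning that no Tur\'an densities decrease strictly to it. Frankl and R\"odl~\cite{FranklRodl} found the first non-jumps, and Gu~\cite{Gu} recently disproved the conjecture for $r\ge5$; see Gillott and Shaw~\cite{GillottShaw}. For sufficiently large $r$, Chen and Liu showed that the densities of single $r$-graphs are dense in $[r!/r^r,1]$; see~\cite[Section~1]{XiaoYang}. These results leave open whether the $r$-graphs of density $r!/r^r$ can be recognized.

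Undecidability is known at larger thresholds. Li, Liu, and Liu proved that comparing a Tur\'an density with a rational number is undecidable; see~\cite[Section~1]{LiLiu}. Li and Liu~\cite[Theorems~1.1 and~1.2]{LiLiu} then reduced the halting problem to the comparison of $\pi(\cF)$ with one fixed rational $\tau_r$, for each $r\ge3$. Their thresholds satisfy
\[
 1-10^{-62}<\tau_3<1,\qquad \tau_r=\frac92\,\tau_3\cdot\frac{r!}{r^r}.
\]
Their reduction outputs a single hypergraph for $r=3$ and a finite family for $r\ge4$.

We lower the threshold to $r!/r^r$ for all $r\ge4$, and use a single hypergraph for all $r\ge5$. Throughout, $\mathsf U$ is a fixed universal Turing machine and $\beta$ is a binary input word.

\begin{theorem}\label{thm:main}
Let $r\ge4$. From $\beta$ one can compute a finite family $\cF_{r,\beta}$ of $r$-graphs such that
\[
 \pi(\cF_{r,\beta})=\frac{r!}{r^r}\ \text{ if $\mathsf U(\beta)$ does not halt},\qquad
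 \pi(\cF_{r,\beta})>\frac{r!}{r^r}\ \text{ if $\mathsf U(\beta)$ halts}.
\]
For $r\ge5$, the family consists of a single $r$-graph.
\end{theorem}

The threshold is best possible. Indeed, for $\tau<r!/r^r$, the theorem of Erd\H{o}s reduces the comparison of $\pi(\cF)$ with $\tau$ to testing whether some member of $\cF$ is $r$-partite.

The same proof gives many other thresholds. For nonnegative vertex weights $\x$ on an $r$-graph $G$, put $x_e\coloneqq\prod_{v\in e}x_v$ and
\[
 \lambda(G;\x)\coloneqq\sum_{e\in G}x_e,\qquad
 \lambda(G)\coloneqq\max_{\sum_vx_v=1}\lambda(G;\x),\qquad
 \kappa(G)\coloneqq r^r\lambda(G).
\]
Thus a single edge has $\kappa=1$.

\begin{theorem}\label{thm:join}
Let $J$ be a $k$-graph with an edge, where $k\ge1$, and let $r\ge k+4$. Then the dichotomy of Theorem~\ref{thm:main} can be realized with $\kappa(J)\,r!/r^r$ in place of $r!/r^r$. A single forbidden $r$-graph suffices if also $r\ge k\,v(J)$.
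\end{theorem}

Gillott and Shaw~\cite[Section~2]{GillottShaw} showed that these thresholds are non-jumps for $r\ge k+5$, and that the numbers $\kappa(J)$ are dense in $[1,\infty)$.

The arguments of~\cite{LiLiu} for complexity, gaps and independence now apply at the smallest positive density.

\begin{corollary}\label{cor:consequences}
For each fixed $r\ge5$, the following hold.
\begin{enumerate}
\item The set of $r$-graphs $F$ with $\pi(F)=r!/r^r$ is $\Pi^0_1$-complete.
\item For every computable $\eps\colon\mathbb N\to\mathbb Q_{>0}$, some $r$-graph $F$ satisfies $0<\pi(F)-r!/r^r<\eps(v(F))$.
\item For every consistent computably axiomatized extension of\/ $\mathrm{ZFC}$, there is an $r$-graph $F$ for which the equality $\pi(F)=r!/r^r$ is true and independent of that theory.
\end{enumerate}
For $r=4$, the same statements hold for finite families, with $v(F)$ replaced by the largest order of a member.
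\end{corollary}

Two cases are not settled here. We do not know whether a single $4$-graph suffices in Theorem~\ref{thm:main}. We also make no improvement for $r=3$, where the analogous theorem would imply that $2/9$ is not a jump.

\paragraph{Proof outline.}
Our $4$-graphs have two parts $X$ and $Y$, and each edge takes two vertices from each part. Starting from a complete $4$-partite $4$-graph, we allow certain pairs in one part to use their own bipartition of the other part. An exact identity shows that this keeps $\kappa\le1$, with a quadratic loss for each unbalanced bipartition. We then add one marked edge. If its weight exceeds the losses, a lower bound on vertex weights spreads through the hypergraph and produces a finite set closed under two unary functions. It is undecidable whether such a set can satisfy a given universal sentence. Weighing a single marked edge against a quadratic defect is an idea from~\cite{LiLiu}.

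As in~\cite{LiLiuStability,LiLiu,XiaoYang}, the single forbidden hypergraph is a categorical product. Every edge of our targets meets the parts in the same numbers of vertices. This forces a homomorphism from the product to select one factor, on which it gives $r$ compatible maps. We combine five of these maps into a homomorphism from that factor, which is impossible by the choice of the factors.

Section~\ref{sec:prelim} proves the identity, and Section~\ref{sec:weighted} builds the $4$-graphs. Section~\ref{sec:finite} gives the finite forbidden family, and Section~\ref{sec:single} replaces it by one hypergraph. Section~\ref{sec:consequences} proves Corollary~\ref{cor:consequences}.

\section{Lagrangian transfers and switching systems}\label{sec:prelim}
Write $F\to G$ if there is a homomorphism from $F$ to $G$. An $r$-graph \emph{covers pairs} if any two of its vertices lie in a common edge. The \emph{link} of a vertex $v$ is the family of sets $e\setminus\{v\}$, where $e$ is an edge containing $v$. The \emph{join} of hypergraphs on disjoint vertex sets is $G*H\coloneqq\{e\cup f\colon e\in G,\ f\in H\}$. We write $x(S)\coloneqq\sum_{v\in S}x_v$.

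We use four known facts. For the first two see~\cite[Lemma~2.2]{LiLiu} or~\cite{Keevash}, for the third see~\cite{FranklRodl}, and for the last see~\cite[Lemma~7]{GillottShaw}.

\begin{lemma}\label{lem:standard}
The following statements hold.
\begin{enumerate}
\item We have $\pi(\cF)=(r!/r^r)\sup\kappa(G)$, where the supremum is over all finite $r$-graphs $G$ with $F\nrightarrow G$ for every $F\in\cF$.
\item Given a finite family $\cF$, one can compute $\pi(\cF)$ to any prescribed accuracy.
\item Every $r$-graph $G$ with an edge has a subgraph with the same Lagrangian that covers pairs and has an optimal weighting in which each vertex link has weight $r\lambda(G)$.
\item We have $\kappa(G*H)=\kappa(G)\kappa(H)$.
\end{enumerate}
\end{lemma}

A set \emph{cuts} a pair if it contains exactly one of its two vertices. Let $X=X^+\sqcup X^-$ and $Y=Y^+\sqcup Y^-$ be disjoint finite sets. A pair in $X$ is \emph{crossing} if $X^-$ cuts it, and a pair in $Y$ is crossing if $Y^-$ cuts it. A \emph{switching system} assigns a set $C(e)\subseteq Y$ to each $e\in\binom X2$ and a set $C(f)\subseteq X$ to each $f\in\binom Y2$, subject to two conditions.
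\begin{enumerate}[label=(S\arabic*)]
\item If $e$ is not crossing then $C(e)=Y^-$, and if $f$ is not crossing then $C(f)=X^-$.
\item If $e$ and $f$ are both crossing, then $C(e)$ cuts $f$ or $C(f)$ cuts $e$.
\end{enumerate}
Its \emph{switching graph} is the $4$-graph of all sets $e\cup f$ such that $C(e)$ cuts $f$ and $C(f)$ cuts $e$. This is a two-sided analogue of the crossed blowups and cut templates of~\cite{HouEtAl,LiLiuStability}.

Given nonnegative weights, define the imbalances
\[
 d_e\coloneqq\tfrac12x(Y)-x(C(e)),\quad d_f\coloneqq\tfrac12x(X)-x(C(f)),\quad
 s\coloneqq\tfrac12x(X)-x(X^-),\quad t\coloneqq\tfrac12x(Y)-x(Y^-).
\]

\begin{lemma}\label{lem:identity}
Every switching graph $T_0$ satisfies
\[
 \lambda(T_0;\x)=\frac{x(X)^2x(Y)^2}{16}-s^2t^2-\sum_e x_ed_e^2-\sum_f x_fd_f^2,
\]
where the sums run over the crossing pairs in $X$ and in $Y$, respectively.
\end{lemma}
\begin{proof}
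For $e\in\binom X2$ and $f\in\binom Y2$, let $\chi_e$ and $\chi_f$ indicate that these pairs are crossing. Let $I$ indicate that $C(f)$ cuts $e$, and let $I'$ indicate that $C(e)$ cuts $f$. Conditions S1 and S2 give $(I-\chi_e)(I'-\chi_f)=0$, that is,
\[
 II'=I\chi_f+I'\chi_e-\chi_e\chi_f.
\]
Put $U\coloneqq x(X)^2/4$ and $V\coloneqq x(Y)^2/4$. The pairs in $X$ cut by $C(f)$ have total weight $U-d_f^2$, and the crossing pairs in $X$ have total weight $U-s^2$. The analogous formulas hold in $Y$. Multiplying the display by $x_ex_f$ and summing, we get
\[
 \lambda(T_0;\x)=U(V-t^2)+V(U-s^2)-(U-s^2)(V-t^2)-\sum_ex_ed_e^2-\sum_fx_fd_f^2.
\]
The first three terms add up to $UV-s^2t^2$.
\end{proof}

\section{A four-uniform weighted construction}\label{sec:weighted}

\subsection{Models and the marked edge}
Let $K\coloneqq10^{12}$. A model is specified by the following data:
\begin{itemize}
\item disjoint finite sets $P$, $Q$ and $Q_\circ$, possibly empty;
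\item partial maps $g_1,g_2\colon P\rightharpoonup Q$ and $h\colon Q\cup\{q_*\}\rightharpoonup P$, where $q_*$ is a new vertex, such that $h(g_i(p))\ne p$ whenever the left side is defined;
\item for each $q\in Q_\circ$, a set $D_q$ of at most three vertices of the set $X$ below.
\end{itemize}
The vertex set consists of
\begin{align*}
 X&\coloneqq\{a_0,a_1,a_2,m_1,m_2,w,p_1,\ldots,p_{K+1}\}\sqcup P,& X^-&\coloneqq\{a_0,a_1,a_2\},\\
 Y&\coloneqq\{b_0,b_1,n_1,n_2,q_\dagger,q_*,q_1,\ldots,q_{K+1}\}\sqcup Q\sqcup Q_\circ,& Y^-&\coloneqq\{b_0,b_1\}.
\end{align*}
The individually named vertices are the \emph{roots}. Put $A\coloneqq\{a_1,a_2\}$, $M\coloneqq\{m_1,m_2\}$ and $N\coloneqq\{n_1,n_2\}$. In the next table, $i\in\{1,2\}$, and an undefined value of $g_i$ or $h$ is omitted from the set.
\[
\renewcommand{\arraystretch}{1.15}
\begin{array}{l|l||l|l}
 \text{pair }e\subseteq X&C(e)&\text{pair }f\subseteq Y&C(f)\\ \hline
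 m_1a_0&\{b_1\}\cup N&n_1b_0&A\cup\{w\}\\
 m_1a_i&\{b_1,q_1\}&n_1b_1&A\cup M\\
 p_\ell a_i\ \ (\ell<K)&\{b_1,q_{\ell+1}\}&q_\ell b_1\ \ (\ell\le K+1)&A\cup\{p_\ell\}\\
 p_Ka_1&\{b_1,q_{K+1}\}&q_\dagger b_1&\{a_0,a_1,p_K\}\\
 p_Ka_2,\ \ p_{K+1}a_1&\{b_1,q_\dagger\}&qb_1\ \ (q\in Q\cup\{q_*\})&A\cup\{h(q)\}\\
 p_{K+1}a_2&\{b_1,q_*\}&qb_1\ \ (q\in Q_\circ)&D_q\\
 pa_i\ \ (p\in P)&\{b_1,g_i(p)\}&&
\end{array}
\]
These pairs are called \emph{listed}, and they are all crossing. Every other pair has $C(e)=Y^-$ or $C(f)=X^-$.

The first two rows control the weights near the marked edge defined below. The chain $q_1,p_1,q_2,\ldots$ makes $A$ and $b_1$ heavy, and $q_\dagger$ ensures that both vertices of $A$ carry weight. The sets $P$ and $Q$ hold the computation. The set $Q_\circ$ is included for use in Section~\ref{sec:single}.

\begin{lemma}\label{lem:switching}
The table defines a switching system.
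\end{lemma}
\begin{proof}
Only S2 needs checking, and we may assume that $e$ and $f$ are both listed. First let $f=n_1b_0$. The only listed pair not cut by $A\cup\{w\}$ is $m_1a_0$, and $C(m_1a_0)$ cuts $f$.

Now let $f=yb_1$, and suppose that $C(e)$ does not cut $f$. Then $y\in C(e)$, so $y\notin Q_\circ$. If $y=n_1$, then $e=m_1a_0$, which is cut by $A\cup M$. If $y=q_\dagger$, then $e$ is $p_Ka_2$ or $p_{K+1}a_1$, and both are cut by $\{a_0,a_1,p_K\}$. In the remaining cases $e=ua_i$, where $a_i\in C(f)$ and $u\notin C(f)$. For $u\in P$ this is the condition $h(g_i(u))\ne u$.
\end{proof}

The \emph{model} $T$ is this switching graph together with the \emph{marked edge} $M\cup N$. The marked edge does not belong to the switching graph, since neither $M$ nor $N$ is crossing.

\begin{proposition}\label{prop:gain}
If $g_1,g_2,h$ are defined everywhere and $Q_\circ=\varnothing$, then $\kappa(T)>1$.
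\end{proposition}
\begin{proof}
Give weight $1/2$ to each vertex of $M\cup N$, and weight $1$ to every other vertex except $a_1$ and $b_1$. Each $C(f)$ then has weight $x_{a_1}+2$, and each $C(e)$ has weight $x_{b_1}+1$. Take $x_{a_1}=x(X\setminus\{a_1\})-4$ and $x_{b_1}=x(Y\setminus\{b_1\})-2$. These weights are positive, and all imbalances vanish. Rescale the two parts to weight $1/2$ each. By Lemma~\ref{lem:identity}, the switching graph contributes $4^{-4}$, and the marked edge adds a positive amount.
\end{proof}

\subsection{Weight estimates and recovery}
We next prove a converse. Any gain over a single edge yields a closed part of $P$, together with edges that witness the values of the maps.

\begin{proposition}\label{prop:recovery}
Let $G$ be a subgraph of a model $T$, with $\kappa(G)>1$. There is a nonempty set $P'\subseteq P$ such that, for all $p\in P'$ and $i\in\{1,2\}$,
\begin{enumerate}
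\item the vertices $q=g_i(p)$ and $p'=h(q)$ are defined, and $p'\in P'$;
\item $G$ contains $\{p,a_i,q,q_\ell\}$ and $\{p',p_{\ell'},q,b_1\}$ for some $\ell,\ell'\le K$.
\end{enumerate}
\end{proposition}
\begin{proof}
Take weights on $V(T)$ of total $1$ with $\lambda(G;\x)>4^{-4}\ge x(X)^2x(Y)^2/16$. Let $\mu$ be the weight of the marked edge. Lemma~\ref{lem:identity} gives
\begin{equation}\label{eq:raw}
 s^2t^2+\sum_ex_ed_e^2+\sum_fx_fd_f^2+\lambda(T\setminus G;\x)<\mu .
\end{equation}
In particular, $\mu>0$. Every term is homogeneous of degree two in the weights on $X$, and also in those on $Y$. We may therefore rescale so that $x(M)=x(N)=1$, and then $\mu\le1/16$. In the formulas of this proof, the name of a vertex also denotes its weight.

Put $a\coloneqq a_1+a_2$, $\alpha\coloneqq x(X)/2-a$ and $\gamma\coloneqq x(Y)/2-b_1$. Then $s=\alpha-a_0$ and $t=\gamma-b_0$. Define
\[
 \delta_1\coloneqq|\alpha-1|+|s|,\quad \delta_2\coloneqq|\gamma-1|+|t|,\quad
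 \delta_3\coloneqq|\alpha-w|+|s|,\quad \delta_4\coloneqq|\gamma-q_1|+|t|.
\]
By Cauchy--Schwarz and $m_1m_2\le1/4$, the pairs $n_1b_1$ and $n_2b_1$ contribute
\[
 b_1\bigl(n_1(\alpha-1)^2+n_2s^2\bigr)\ge b_1n_1n_2\delta_1^2\ge4\mu b_1\delta_1^2
\]
to \eqref{eq:raw}. Treat in the same way the pairs joining $M$ to $a_0$, those joining $N$ to $b_0$, and those joining $M$ to $A$. Dividing by $\mu$, we obtain
\begin{equation}\label{eq:budget}
 16s^2t^2+S+16R<1,\qquad S\coloneqq4\bigl(b_1\delta_1^2+a_0\delta_2^2+b_0\delta_3^2+a\delta_4^2\bigr).
\end{equation}
Here $R$ is the sum of $\lambda(T\setminus G;\x)$ and the terms of \eqref{eq:raw} belonging to crossing pairs disjoint from $M\cup N$.

We shall also use the bounds
\begin{equation}\label{eq:cycle}
 \begin{aligned}
 a_0,\alpha&\ge1-\delta_1,&\qquad a&\ge1-\delta_3+p_1+\cdots+p_K,\\
 b_0,\gamma&\ge1-\delta_2,& b_1&\ge1-\delta_4+q_2+\cdots+q_K.
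 \end{aligned}
\end{equation}
Those on the left are triangle inequalities. The bound on $a$ follows from $a=x(X\setminus A)-2\alpha$ and $a_0+w\ge2\alpha-\delta_3$. The bound on $b_1$ follows from $b_1=x(Y\setminus\{b_1\})-2\gamma$ and $b_0+q_1\ge2\gamma-\delta_4$.

\begin{claim}\label{clm:small}
We have $\delta_1^2+\delta_2^2+\delta_3^2+\delta_4^2<(0.6)^2$.
\end{claim}
\begin{proof}
Let $\xi\coloneqq a_0+a$ and $\eta\coloneqq b_0+b_1$. Suppose that $\xi+\eta\le1$. Since $2s\ge1-\xi$ and $2t\ge1-\eta$, we have $16s^2t^2\ge1-2(\xi+\eta)$. Also, \eqref{eq:cycle} gives
\begin{align*}
 S&\ge4\bigl[b_1(1-2a_0)+a_0(1-2b_0)+b_0(1-2a)+a(1-2b_1)\bigr]\\
  &=4(\xi+\eta)-8\xi\eta\ge2(\xi+\eta).
\end{align*}
This contradicts \eqref{eq:budget}. Hence $\xi+\eta>1$.

Let $\eps_i\coloneqq\min\{\delta_i,1\}$, with indices modulo $4$, and let $\rho\coloneqq(\sum_i\eps_i^2)^{1/2}$. We have
\[
 \sum_i\eps_{i-1}^2\eps_i^2=(\eps_1^2+\eps_3^2)(\eps_2^2+\eps_4^2)\le\rho^4/4,
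\]
so $\sum_i\eps_{i-1}\eps_i^2\le\rho^3/2$ by Cauchy--Schwarz. Now \eqref{eq:cycle} implies
\begin{equation}\label{eq:rho}
 S\ge4\sum_i(1-\eps_{i-1})\eps_i^2\ge4\rho^2-2\rho^3.
\end{equation}
The last function is unimodal on $[0,2]$ and exceeds $1$ at $0.6$ and at $1.85$. Since $S<1$, we have $\rho\notin[0.6,1.85]$. If $\rho>1.85$, then each $\eps_i^2\ge\rho^2-3>1/4$, and $S>\xi+\eta>1$. Thus $\rho<0.6$, and in particular $\eps_i=\delta_i$ for all $i$.
\end{proof}

\begin{claim}\label{clm:chain}
We have $p_\ell,q_\ell>1/250$ for every $\ell\le K$, and $a,b_1\ge K/250$.
\end{claim}
\begin{proof}
Keep the notation $\rho=(\sum_i\delta_i^2)^{1/2}<0.6$. Then $\alpha,\gamma>0.4$. Put
\[
 (z_1,z_2,\ldots,z_{2K})\coloneqq(q_1/\gamma,\ p_1/\alpha,\ \ldots,\ q_K/\gamma,\ p_K/\alpha),
 \qquad \bar z_j\coloneqq\min\{z_j,\tfrac12\}.
\]
The sum $R$ includes $b_1q_\ell(\alpha-p_\ell)^2$ for $\ell\le K$, and $ap_\ell(\gamma-q_{\ell+1})^2$ for $\ell<K$. These are the terms $z_j(1-z_{j+1})^2$ for $j<2K$, with coefficient $b_1\gamma\alpha^2$ or $a\alpha\gamma^2$. By \eqref{eq:cycle}, each coefficient is at least a product of four factors $1-\delta_i$ in which no index occurs more than twice. At most one $\delta_i$ exceeds $\rho/\sqrt2$. Each coefficient is therefore at least
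\[
 (1-\rho)^2(1-\rho/\sqrt2)^2\ge\tfrac5{16}(1-\rho)^2.
\]
Next, $z_j(1-z_{j+1})^2\ge\bar z_j-\bar z_{j+1}$. This is clear if $z_{j+1}\ge1/2$. Otherwise the left side is at least $\bar z_j(1-2z_{j+1})\ge\bar z_j-z_{j+1}$. Telescoping, and using \eqref{eq:budget} and \eqref{eq:rho}, we find that
\begin{equation}\label{eq:telescoped}
 5(1-\rho)^2\bar z_j>5(1-\rho)^2\bar z_1+4\rho^2-2\rho^3-1\qquad(1\le j\le2K).
\end{equation}
Moreover,
\[
 z_1\ge1-\frac{\delta_4}{1-\delta_2}\ge1-\delta_2-\delta_4\ge1-\tfrac32\rho.
\]
If $\rho\le1/3$, then $\bar z_1=1/2$, and the right side of \eqref{eq:telescoped} is at least $1/9$. Otherwise $\bar z_1\ge1-\frac32\rho$. Writing $\rho=\frac12+u$, where $u<0.1$, we then bound the right side from below by
\[
 \frac1{16}-\frac58u+\frac{39}4u^2-\frac{19}2u^3\ge\frac1{16}-\frac58u+8u^2>\frac1{20}.
\]
In both cases $z_j>1/100$. This gives the bounds on $p_\ell$ and $q_\ell$, and \eqref{eq:cycle} gives those on $a$ and $b_1$.
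\end{proof}

Since $4b_1\delta_1^2<1$, we now have $\delta_1<10^{-3}$. Thus $\alpha$ and $a_0$ are within $10^{-3}$ of $1$. Then $4a_0\delta_2^2<1$ gives $\gamma>0.49$. Together with $R<1/16$, these estimates give two propagation rules.
\begin{enumerate}[label=(P\arabic*)]
\item If $y\in Y^+\setminus N$ has weight at least $1/250$, then $|d_{yb_1}|<10^{-3}$. In particular, if $C(yb_1)=A\sqcup Z$, then $x(Z)>0.99$.
\item If $u\in X^+\setminus M$ and $a_i$ both have weight greater than $0.99$, then $|d_{ua_i}|<0.26$. In particular, if $C(ua_i)=\{b_1\}\sqcup Z$, then $x(Z)>0.2$.
\end{enumerate}

Rule P1 at $q_K$ gives $|\alpha-p_K|<10^{-3}$. At least one of $a_1,a_2$ exceeds $1$. If $a_2>1$, then $q_\dagger>0.2$ by P2. If $a_1>1$, the rules give in turn $q_{K+1}>0.2$, $p_{K+1}>0.99$ and $q_\dagger>0.2$. In either case, P1 at $q_\dagger$ gives
\[
 |\alpha+a_2-a_0-p_K|<10^{-3},
\]
so $|a_2-1|<0.003$. Hence $a_2>0.99$ and $a_1=a-a_2>1$. It follows that $p_{K+1}>0.99$ and $q_*>0.2$. By P1, the vertex $h(q_*)$ is defined and has weight greater than $0.99$.

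Let $P'$ be the set of vertices of $P$ with weight greater than $0.99$. We have just seen that $P'$ is nonempty. Rules P2 and P1 prove (i), and also show that $q>0.2$. The $K$ sets $\{p,a_i,q,q_\ell\}$ with $\ell\le K$ are edges of $T$, of total weight at least $0.99^2\cdot0.2\cdot K/250>R$. At least one of them therefore belongs to $G$. The same argument applies to the edges $\{p',p_{\ell'},q,b_1\}$.
\end{proof}

\subsection{Finite algebras and admissible hypergraphs}
Gurevich~\cite{Gurevich} proved that sentences with one universal quantifier, equality and two unary function symbols form a conservative reduction class; see~\cite[Section~4.1]{BGG}. We use the resulting form of Trakhtenbrot's theorem.

\begin{theorem}[Gurevich]\label{thm:gurevich}
From $\beta$ one can compute a quantifier-free formula $\psi_\beta(z)$, using equality and two unary function symbols $\sigma_1,\sigma_2$, such that $\mathsf U(\beta)$ halts if and only if\/ $\forall z\,\psi_\beta(z)$ holds in some nonempty finite structure.
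\end{theorem}

Fix $\beta$. By adding the conjunct $\sigma_1(z)=\sigma_1(z)$, we may assume that $\psi_\beta$ contains a function symbol. In a model, interpret $\sigma_i$ as the partial map $(h\circ g_i)^2$ on $P$. The model is \emph{admissible} if
\begin{enumerate}[label=(A\arabic*)]
\item the partial map $(p,i)\mapsto g_i(p)$ is injective;
\item $|Q_\circ|\le1$;
\item $\psi_\beta(p)$ holds at every $p\in P$ at which all its terms are defined.
\end{enumerate}

\begin{lemma}\label{lem:targets}
For every $\beta$, some admissible model $T$ has $Q_\circ=\varnothing$ and $\kappa(T)\ge1$. If\/ $\mathsf U(\beta)$ halts, it can be chosen with $\kappa(T)>1$.
\end{lemma}
\begin{proof}
For the first assertion take $P=Q=\varnothing$. For the second, let $(D,\sigma_1,\sigma_2)$ be a finite structure satisfying $\forall z\,\psi_\beta(z)$. Put $P=D\times\{0,1\}$, $Q=P\times\{1,2\}$ and $g_i(p)=(p,i)$. Define $h$ by
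\[
 h(g_i(z,0))=(z,1),\qquad h(g_i(z,1))=(\sigma_i(z),0),
\]
and choose $h(q_*)\in P$ arbitrarily. Then $h\circ g_i$ has no fixed point, and its square acts as $\sigma_i$ on each copy of $D$. The model is admissible, and Proposition~\ref{prop:gain} applies.
\end{proof}

We prove Theorems~\ref{thm:main} and~\ref{thm:join} together. Fix a $k$-graph $J$ and $r\ge k+4$. For Theorem~\ref{thm:main}, take $k=0$ and $J=\{\varnothing\}$, with $v(J)=0$ and $\kappa(J)=1$. Let $J_r$ be the $(r-4)$-graph obtained by adding the same $r-4-k$ new \emph{apex} vertices to every edge of $J$. By Lemma~\ref{lem:standard}(iv),
\begin{equation}\label{eq:join}
 \kappa(G*J_r)=\kappa(G)\kappa(J)\qquad\text{for every $4$-graph }G.
\end{equation}

An $r$-graph is \emph{admissible} if it embeds in $T*J_r$ for some admissible model $T$. This property is decidable. Indeed, we may delete the unused vertices of $P\cup Q\cup Q_\circ$, making the corresponding values of the maps undefined. This preserves A1--A3 and leaves finitely many models to inspect.

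\section{An effective finite forbidden family}\label{sec:finite}
To obtain a finite family, we need the conclusion of Proposition~\ref{prop:recovery} for hypergraphs that are only locally admissible.

\begin{proposition}\label{prop:local}
From $r$, $J$ and $\beta$ one can compute an integer $L_\beta\ge r+1$ with the following property. If some $r$-graph $G$ has $\kappa(G)>\kappa(J)$, and all its subgraphs on at most $L_\beta$ vertices are admissible, then $\mathsf U(\beta)$ halts.
\end{proposition}

A \emph{chart} on $S\subseteq V(G)$ consists of an admissible model $T$ and an injective homomorphism $G[S]\to T*J_r$. It gives each vertex of $S$ a \emph{label}. The label is the name of its image if that image is a root or a vertex of $J_r$, and is $P$, $Q$ or $Q_\circ$ otherwise. A \emph{fact} is a statement about one or two vertices of $G$, of one of the forms
\[
 \text{``$v$ has a specified label''},\qquad g_i(u)=v,\qquad h(u)=v,\qquad v\in D_u.
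\]
A chart \emph{satisfies} a fact if its domain contains the vertices involved and the statement holds for their images. At most $cL^2$ facts concern a given set of $L$ vertices, where $c$ is computable from $r$ and $J$.

A family of charts is \emph{$L$-full} if it is closed under restriction and contains a chart on every set of at most $L$ vertices. The next lemma is a variant of the bounded search in~\cite[Lemma~2.3]{LiLiu}, which is credited there to Li, Liu, and Liu.

\begin{lemma}\label{lem:freeze}
Given $L$ and $n$, one can compute $L'$ with the following property. Let $\Phi$ be an $L'$-full family, and let $\cA$ be a set of facts of which each chart in $\Phi$ satisfies at most $n$. Then there are a set $\cT\subseteq\cA$ with $|\cT|\le n$ and an $L$-full family $\Phi'\subseteq\Phi$ such that a chart in $\Phi'$ satisfies a fact of $\cA$ concerning its domain if and only if that fact lies in $\cT$.
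\end{lemma}
\begin{proof}
Set $L_{n+1}=0$, $L_j=L+cL^2L_{j+1}$ for $0\le j\le n$, and $L'=L_0$. Call a set $\cT\subseteq\cA$ of size $j\le n+1$ \emph{viable} if every set of at most $L_j$ vertices is contained in the domain of a chart in $\Phi$ satisfying all of $\cT$. The empty set is viable, and no set of size $n+1$ is viable. Choose a largest viable set $\cT$, of size $j$.

Let $|S|\le L$. For each fact $\varphi\in\cA\setminus\cT$ concerning $S$, choose a set $S_\varphi$ of at most $L_{j+1}$ vertices witnessing that $\cT\cup\{\varphi\}$ is not viable. Some chart satisfying $\cT$ contains $S$ and all the sets $S_\varphi$ in its domain. It satisfies none of these facts $\varphi$. The restrictions to $S$ of the charts so obtained, together with their further restrictions, form $\Phi'$.
\end{proof}

We call the passage from $\Phi$ to $\Phi'$ \emph{freezing} the facts in $\cA$.

\begin{proof}[Proof of Proposition~\ref{prop:local}]
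By Lemma~\ref{lem:standard}(iii), we may assume that $G$ covers pairs and has a weighting of total $1$ in which every link has weight at least $r^{1-r}$. Start with the $L_\beta$-full family of all charts. Every family used below is obtained from it by at most four successive shrinking steps, and every chart that we need has a domain of computably bounded size. Working backwards through Lemma~\ref{lem:freeze} therefore gives a suitable $L_\beta$, independent of $G$.

\emph{Labels.} Choose a maximal set $W$ of vertices with pairwise disjoint links. All $(r-1)$-sets together have weight at most $1$, so $|W|\le r^{r-1}$. Freeze all label facts about vertices of $W$, together with all label facts for labels other than $P$ and $Q$. A chart satisfies boundedly many of these, by injectivity and A2.

For each vertex $v$ there are $v'\in W$ and an $(r-1)$-set $Z$ lying in the links of both. Every edge of $T*J_r$ has exactly two vertices in $X$ and two in $Y$. Hence a chart containing $Z\cup\{v,v'\}$ puts $v$ and $v'$ in the same one of the parts $X$, $Y$ and $V(J_r)$. With the frozen facts, this determines the label of $v$. Keep only the charts that give every vertex its determined label. This divides the fullness parameter by at most $r+1$. We now name vertices of $G$ by their labels, and write $P,Q,Q_\circ$ for the sets of vertices with those labels.

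\emph{Certified vertices.} Say that $q\in Q$ is \emph{certified by} $(p,i)\in P\times\{1,2\}$ if $G$ has edges containing $\{p,a_i,q,q'\}$ and $\{p,a_i,q,q''\}$, where $q,q',q''\in Q$ are distinct. Every chart containing these two edges satisfies $g_i(p)=q$.

At most three vertices of $Q$ are uncertified. To see this, take four vertices of $Q$, an edge through each of their six pairs, and a chart containing these edges. In this chart, the edge through $qq'$ has an $X$-pair $pa_i$ with $g_i(p)\in\{q,q'\}$. One of the four vertices arises as this value for two different pairs. By A1 the same $(p,i)$ is used both times, so that vertex is certified.

Freeze the facts $g_i(p)=q$ with $q$ uncertified. By A1, a chart satisfies at most three of them. Call the resulting family $\Phi$.

\emph{A global model.} We make the next applications of Lemma~\ref{lem:freeze} separately, starting from $\Phi$ each time. For each $(p,i)$, freeze the facts $g_i(p)=v$, where $v\in V(G)$. This gives a family $\Phi_{p,i}$ and a value $g_i(p)\in Q$, possibly undefined. For each vertex $q$ labeled $Q$ or $q_*$, obtain a family $\Phi_q$ and a value $h(q)$ in the same way. For $q\in Q_\circ$, obtain a family $\Phi_q$ and a set $D_q$ of size at most three.

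Suppose that these values satisfy $g_i(p)=q$ and $h(q)=p$. If $q$ is uncertified, then $g_i(p)=q$ holds in every chart of $\Phi$ containing $p$ and $q$, since this fact was frozen. If $q$ is certified by $(p',i')$, then A1, applied to a chart of $\Phi_{p,i}$ containing $p$ and the two certifying edges, shows that $(p',i')=(p,i)$. In both cases, a suitable chart of $\Phi_q$ satisfies $g_i(p)=q$ and $h(q)=p$. This is impossible in a model.

The chosen values therefore define a model $T$, after any absent roots have been added. We claim that $G\subseteq T*J_r$. By its labels, each edge of $G$ is the union of a pair $e\subseteq X$, a pair $f\subseteq Y$ and an edge of $J_r$. Suppose that $e\cup f$ is not the marked edge. Then $C(e)$ cuts $f$ in every chart containing this edge. If $e=pa_i$ with $p\in P$, a chart of $\Phi_{p,i}$ gives the same set $C(e)\cap f$ as $T$ does. For all other $e$, this set is determined by the labels. Thus $C(e)$ cuts $f$ in $T$. Using the families $\Phi_q$, we see likewise that $C(f)$ cuts $e$ in $T$.

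\emph{Recovery.} Let $G'\subseteq T$ consist of the intersections of the edges of $G$ with $X\cup Y$. Then $G\subseteq G'*J_r$, so $\kappa(G')>1$ by \eqref{eq:join}. Proposition~\ref{prop:recovery}, which does not require admissibility, gives a nonempty set $P'$ closed under both maps $\sigma_i=(h\circ g_i)^2$.

Fix $p\in P'$. Evaluating the terms of $\psi_\beta$ at $p$ uses a computably bounded number of values of $g_1$, $g_2$ and $h$. For each such value, take the edge of $G'$ supplied by Proposition~\ref{prop:recovery}(ii) and extend it to an edge of $G$. By the table, these edges force the same values in any chart of $\Phi$ containing them. Such a chart is injective and its model satisfies A3, so $\psi_\beta(p)$ holds in $(P',\sigma_1,\sigma_2)$. By Theorem~\ref{thm:gurevich}, $\mathsf U(\beta)$ halts.
\end{proof}

Let $\cB$ be the family of nonadmissible $r$-graphs on at most $L_\beta$ vertices, taken up to isomorphism. It is computable. Its members have edges, since a model with nowhere defined maps and $Q_\circ=\varnothing$ is admissible for every size of $P$. It is nonempty, since an embedding of $K_{r+1}^{(r)}$ in $T*J_r$ would put all vertices in the same part.

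For $B\in\cB$, form the \emph{extension} $E(B)$ by adding, for each pair of vertices of $B$, an edge consisting of that pair and $r-2$ new vertices. Then $E(B)$ is connected, and every homomorphism from $E(B)$ is injective on $V(B)$.

\begin{corollary}\label{cor:family}
The family $\cF\coloneqq\{E(B)\colon B\in\cB\}$ satisfies $\pi(\cF)\ge\kappa(J)\,r!/r^r$, with strict inequality if and only if\/ $\mathsf U(\beta)$ halts.
\end{corollary}
\begin{proof}
If $T$ is an admissible model, then $E(B)\nrightarrow T*J_r$ for every $B\in\cB$. Lemma~\ref{lem:standard}(i), Lemma~\ref{lem:targets} and \eqref{eq:join} give the inequality, and its strictness on halting inputs.

Conversely, suppose that the inequality is strict. By Lemma~\ref{lem:standard}, there is an $r$-graph $G$ with $\kappa(G)>\kappa(J)$ that covers pairs and receives no homomorphism from a member of $\cF$. A copy of $B$ in $G$ would extend to a homomorphism $E(B)\to G$. Hence $G$ contains no member of $\cB$, and Proposition~\ref{prop:local} applies.
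\end{proof}

\section{A single forbidden hypergraph}\label{sec:single}
The \emph{categorical product} of $r$-graphs $H_1,\ldots,H_d$ is the $r$-graph on $V(H_1)\times\cdots\times V(H_d)$ whose edges are the $r$-sets that project onto an edge in every coordinate. We show that the product of the extensions $E(B)$ has the same density dichotomy as their family.

\subsection{Selecting a factor}
The next lemma extends the row-or-column argument of~\cite[Section~4]{LiLiuStability}. Its proof uses the spectral method for products of complete graphs~\cite{ADFS}.

\begin{lemma}\label{lem:factor}
Let $r\ge3$, and let $H_1,\ldots,H_d$ be connected $r$-graphs with edges. Color the vertices of their product so that all edges have the same multiset of colors, and suppose that this multiset contains at least two different colors. Then, for some $j$, the color of a vertex depends only on its $j$th coordinate.
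\end{lemma}
\begin{proof}
Consider a \emph{box} $e_1\times\cdots\times e_d$ with $e_i\in H_i$, and identify it with $[r]^d$. Let $u$ be the indicator of a color on the box. Let $\Pi u(v)$ be the average of $u$ over the points that differ from $v$ in every coordinate. Averaging over the edges of the box through $v$ shows that $u+(r-1)\Pi u$ is constant.

Decompose $u$ into components that have mean zero in a given set of coordinates and do not depend on the others. On a component involving $n$ coordinates, $\Pi$ acts as multiplication by $(-1/(r-1))^n$. Since $1+(r-1)(-1/(r-1))^n\ne0$ for $n\ge2$, all components with $n\ge2$ vanish. Thus $u$ is a sum of functions of single coordinates. At most one summand is nonconstant, as otherwise $u$ would take at least three values.

Each color class in the box is therefore a nonempty proper subset determined by one coordinate. Two such subsets determined by different coordinates would intersect. Hence the coloring of the box depends on exactly one coordinate, which we call its \emph{direction}.

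Suppose that two boxes differ only in the $i$th edge, and that these two edges share a vertex $v$. On the common slice with $i$th coordinate $v$, the coloring is constant if the direction of either box is $i$. Otherwise it depends on exactly the direction of that box. The two boxes thus have the same direction. By connectedness, all boxes have the same direction $j$. Moving along an edge in a factor other than $H_j$ never changes the color, and the conclusion follows.
\end{proof}

\subsection{Reconstruction from five maps}
Fix an admissible model $T$ with $Q_\circ=\varnothing$. Throughout this subsection, $X$ and $Y$ denote its parts. Enlarge $T$ to a model $T^+$ as follows. Add to $P$ a vertex $p_\circ$ at which $g_1$ and $g_2$ are undefined. For each $y\in Y^+\setminus N$, add to $Q_\circ$ a vertex $y^\circ$ with $C(y^\circ b_1)=C(yb_1)$. No new vertex belongs to any set $C(\cdot)$.

A \emph{row} is an element of $X^5\cup Y^5$. Rows $\boldsymbol u,\boldsymbol u'\in X^5$ and $\boldsymbol y,\boldsymbol y'\in Y^5$ are \emph{compatible} if
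\[
 \{u_{i_1},u'_{i_2},y_{i_3},y'_{i_4}\}\in T\qquad\text{for all distinct }i_1,i_2,i_3,i_4\in[5].
\]

\begin{lemma}\label{lem:five}
There is a map $\theta$ from rows to $V(T^+)$ that sends any four compatible rows onto an edge of $T^+$.
\end{lemma}
\begin{proof}
Partition $V(T)$ into \emph{blocks}, namely $M$, $N$ and singletons. Each set $C(e)\subseteq Y$ consists of $b_1$ and at most one other block. Each set $C(f)\subseteq X$ is a union of at most three blocks.

We count the entries of a row with multiplicity. For $\boldsymbol u\in X^5$, let $\theta(\boldsymbol u)$ be an entry from a block containing at least two entries. If there is no such block, let $\theta(\boldsymbol u)=p_\circ$. For $\boldsymbol y\in Y^5$, use the first applicable rule below.
\begin{itemize}
\item If some vertex occurs at least three times, let $\theta(\boldsymbol y)$ be that vertex.
\item If $N$ contains at least three entries, let $\theta(\boldsymbol y)=n_2$, which is then an entry.
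\item Otherwise, let $\theta(\boldsymbol y)=y^\circ$ for some entry $y\in Y^+\setminus N$.
\end{itemize}
We will see that the entry required by the last rule exists whenever $\boldsymbol y$ is one of four compatible rows. If it does not exist, define $\theta(\boldsymbol y)$ arbitrarily.

Fix four compatible rows, and put $e_0\coloneqq\{\theta(\boldsymbol u),\theta(\boldsymbol u')\}$ and $f_0\coloneqq\{\theta(\boldsymbol y),\theta(\boldsymbol y')\}$. For $i\ne j$, call $u_iu'_j$ an \emph{$X$-selection} and $y_iy'_j$ a \emph{$Y$-selection} on the positions $\{i,j\}$.

No set $C(\cdot)$ cuts $M$ or $N$, so the marked edge is the only edge containing either of them. If an $X$-selection equals $M$, then every $Y$-selection on disjoint positions equals $N$, and vice versa. The disjointness graph on $\binom{[5]}2$ is the Petersen graph, which is connected and not bipartite. Hence, if one selection is $M$ or $N$, then all $X$-selections are $M$ and all $Y$-selections are $N$. The four rows are then constant, and $e_0\cup f_0=M\cup N$.

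From now on assume that no selection is $M$ or $N$. If a set cuts all selections from two rows within a set of at least three positions, then on those positions one row lies inside the set and the other lies outside. This gives the following property.
\begin{enumerate}[label=($*$)]
\item Given a selection $e$ from one part, on the three remaining positions one row of the other part lies inside $C(e)$ and the other row lies outside $C(e)$.
\end{enumerate}

\emph{Step 1: $C(e)$ cuts $f_0$ for every $X$-selection $e$.} Call a block containing at least three entries of a row its \emph{majority block}. Suppose that a $Y$-row contains $b_1$ at some position. Apply ($*$) to the triple formed by this position and any two others. It shows that any two entries different from $b_1$ lie in the same block, so the row has a majority block.

A $Y$-row without a majority block therefore avoids $b_1$. It has at most four entries in $\{b_0\}\cup N$, so the last rule for $\theta$ can be applied. It cannot have three entries in $C(e)$, and its image also lies outside $C(e)$. For a row with a majority block, the image lies in that block, and the block is represented on every triple of positions. In both cases, the image of the row is on the same side of $C(e)$ as its three entries in ($*$). This proves Step~1.

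\emph{Step 2: $C(f_0)$ cuts $e_0$.} We first find $Y$-selections $f$ with $C(f)=C(f_0)$ on two different pairs of positions. Suppose that $f_0$ contains $b_1$ or $n_1$, say as $\theta(\boldsymbol y')$. This vertex occurs at least three times in $\boldsymbol y'$, and $\theta(\boldsymbol y)$ is $y_i$ or $y_i^\circ$ for some $i$. Pairing position $i$ with two other positions at which $\theta(\boldsymbol y')$ occurs gives the required selections.

If $f_0$ contains neither vertex, then $C(f_0)=X^-$. Suppose that the required selections do not exist. Then all $Y$-selections within some four positions are listed, and hence crossing. On these positions, one row lies in $Y^-$. That row contains $b_1$ at most twice, so it has $b_0$ on at least two of the four positions. The only listed pair containing $b_0$ is $n_1b_0$. The other row therefore equals $n_1$ on all four positions, contrary to $n_1\notin f_0$.

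Apply ($*$) to the two selections. The two complementary triples intersect and together cover at least four positions. Thus, on four positions, one $X$-row lies inside $C(f_0)$ and the other lies outside. The inside row has two entries in a common block, because $C(f_0)$ contains at most three blocks. In either row, a block containing two entries is represented on these four positions. Since $p_\circ\notin C(f_0)$, the images of the two rows lie on opposite sides of $C(f_0)$.

\emph{Step 3: $C(e_0)$ cuts $f_0$.} Suppose first that $p_\circ\notin e_0$. By Step~2, some vertex of $e_0$ lies outside $M$, and it therefore occurs at least twice in its row. Hence $e_0$ is an $X$-selection, and Step~1 applies.

Now let $\theta(\boldsymbol u)=p_\circ$, so that the entries of $\boldsymbol u$ are distinct. By Step~2, four of them lie outside $C(f_0)$, and $v\coloneqq\theta(\boldsymbol u')$ is an entry of $\boldsymbol u'$. If $v\notin A$, then $C(e_0)=Y^-$, and by Step~1 it suffices to find an unlisted $X$-selection. For $v=a_0$, pair it with an entry of $\boldsymbol u$ other than $m_1$ in a different position. For $v\in X^+$, pair it with an entry of $\boldsymbol u$ from $X^+$ in a different position. This is possible because $\boldsymbol u$ has at least two entries in $X^+$.

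Finally, let $v=a_i\in A$. Then $C(e_0)=\{b_1\}$, so we must show that $b_1\in f_0$. Suppose not. Then $C(f_0)$ is $A\cup\{a_0\}$ or $A\cup\{w\}$. Let $u$ range over four entries of $\boldsymbol u$ outside this set. Since $a_i$ is repeated in $\boldsymbol u'$, each $ua_i$ is an $X$-selection. By Step~1, $C(ua_i)=\{b_1,y(u)\}$ for some $y(u)\in f_0$. The value $y(u)=b_0$ requires $u\in\{a_0,m_2,w\}\setminus C(f_0)$, so it occurs at most twice. By the table and A1, every other value occurs at most once. As $|f_0|=2$, this accounts for at most three of the four entries, a contradiction.

Steps~2 and~3 show that $e_0\cup f_0\in T^+$.
\end{proof}

\subsection{The product of the extensions}
\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:join}]
Corollary~\ref{cor:family} proves both statements for finite families. Assume now that $r\ge\max\{5,k\,v(J)\}$, and let
\[
 F_\beta\coloneqq\prod_{B\in\cB}E(B).
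\]
This $r$-graph is computable from $\beta$. It maps to each factor, so Lemma~\ref{lem:standard}(i) and Corollary~\ref{cor:family} give $\pi(F_\beta)\le\kappa(J)\,r!/r^r$ on nonhalting inputs. By Lemma~\ref{lem:targets} and \eqref{eq:join}, both required lower bounds follow once we show that
\[
 F_\beta\nrightarrow T*J_r\qquad\text{for every admissible model $T$ with }Q_\circ=\varnothing.
\]

Suppose that $\phi$ is such a homomorphism. Color the target using one color for each of $X$, $Y$ and $V(J)$, and a separate color for each apex. Pull this coloring back by $\phi$. By Lemma~\ref{lem:factor}, it depends only on the coordinate of one factor $E(B)$.

In every other factor, fix an edge and number its vertices from $1$ to $r$. For $v\in V(E(B))$ and $j\in[r]$, let $\phi_j(v)$ be the image of the product vertex with entry $v$ in $E(B)$ and the $j$th chosen vertex in every other factor. The vertices $\phi_1(v),\ldots,\phi_r(v)$ have a common color, which we assign to $v$. Moreover,
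\begin{equation}\label{eq:rainbow}
 \{\phi_1(v_1),\ldots,\phi_r(v_r)\}\in T*J_r
\end{equation}
for every ordering $v_1,\ldots,v_r$ of an edge of $E(B)$.

Define a map on $V(E(B))$ as follows. Send a vertex $v$ of color $X$ or $Y$ to $\theta(\phi_1(v),\ldots,\phi_5(v))$. Send a vertex with an apex color to that apex. Send a vertex $v$ of color $V(J)$ to a most frequent value among $\phi_1(v),\ldots,\phi_r(v)$, which occurs at least $k$ times.

Consider an edge of $E(B)$. By \eqref{eq:rainbow}, the rows of its four vertices of colors $X$ and $Y$ are compatible, so Lemma~\ref{lem:five} sends them onto an edge of $T^+$. Its $k$ vertices of color $V(J)$ can be given distinct positions carrying their chosen values, so they are sent onto an edge of $J$. We have thus constructed a homomorphism $E(B)\to T^+*J_r$.

This homomorphism is injective on $V(B)$. No edge of $T^+$ contains two vertices of $Q_\circ$, so the image of $V(B)$ contains at most one such vertex. Delete the other vertices of $Q_\circ$. The resulting model is admissible, since A3 imposes no condition at $p_\circ$. Hence $B$ is admissible, contrary to $B\in\cB$.
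\end{proof}

\section{Complexity, gaps and independence}\label{sec:consequences}
\begin{proof}[Proof of Corollary~\ref{cor:consequences}]
By Lemma~\ref{lem:standard}(ii), the relation $\pi(F)\ne r!/r^r$ is computably enumerable. Theorem~\ref{thm:main} is a many-one reduction of the halting problem to it. This proves (i).

Suppose that (ii) fails for some computable $\eps$. Then $\pi(F_\beta)-r!/r^r$ is either zero or at least $\eps(v(F_\beta))$. Computing $\pi(F_\beta)$ to within a third of this quantity would decide whether $\mathsf U(\beta)$ halts, which is impossible.

For (iii) we follow the proof of~\cite[Theorem~1.4]{LiLiu}. Rosser's theorem~\cite{Rosser} gives a true $\Pi^0_1$ sentence independent of the theory. Let $\beta$ encode a search for a counterexample to that sentence. The proof of Theorem~\ref{thm:main}, including the results it quotes, is a proof in ZFC about an explicit algorithm. Hence ZFC proves that the sentence is equivalent to $\pi(F_\beta)=r!/r^r$. This equality is therefore true and independent of the theory.

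For $r=4$, use the family $\cF_{4,\beta}$ in place of $F_\beta$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ADFS} N.~Alon, I.~Dinur, E.~Friedgut, and B.~Sudakov. Graph products, Fourier analysis and spectral techniques. \emph{Geom. Funct. Anal.} 14 (2004), 913--940.
\bibitem{BGG} E.~B\"orger, E.~Gr\"adel, and Y.~Gurevich. \emph{The Classical Decision Problem}. Springer, 1997.
\bibitem{Erdos} P.~Erd\H{o}s. On extremal problems of graphs and generalized graphs. \emph{Israel J. Math.} 2 (1964), 183--190.
\bibitem{ErdosSimonovits} P.~Erd\H{o}s and M.~Simonovits. A limit theorem in graph theory. \emph{Studia Sci. Math. Hungar.} 1 (1966), 51--57.
\bibitem{ErdosStone} P.~Erd\H{o}s and A.~H.~Stone. On the structure of linear graphs. \emph{Bull. Amer. Math. Soc.} 52 (1946), 1087--1091.
\bibitem{FranklRodl} P.~Frankl and V.~R\"odl. Hypergraphs do not jump. \emph{Combinatorica} 4 (1984), 149--159.
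\bibitem{GillottShaw} B.~Gillott and B.~R.~Shaw. A note on hypergraph non-jumps. arXiv:2612.05804, 2026.
\bibitem{Gu} Q.~Gu. Counterexamples to Erd\H{o}s Problem 1075. 2026. Quoted from~\cite[Theorem~3]{GillottShaw}.
\bibitem{Gurevich} Y.~Gurevich. The decision problem for standard classes. \emph{J. Symbolic Logic} 41 (1976), 460--464.
\bibitem{HouEtAl} J.~Hou, H.~Li, X.~Liu, D.~Mubayi, and Y.~Zhang. Hypergraphs with infinitely many extremal constructions. \emph{Discrete Anal.} (2023), Paper No.~18.
\bibitem{Keevash} P.~Keevash. Hypergraph Tur\'an problems. In \emph{Surveys in Combinatorics 2011}, London Math. Soc. Lecture Note Ser. 392, Cambridge University Press, 2011.
\bibitem{LiLiuStability} H.~Li and X.~Liu. A single $3$-graph with infinite stability number. arXiv:2605.21877, 2026.
\bibitem{LiLiu} H.~Li and X.~Liu. Turing universality, computability, and incompleteness in hypergraph Tur\'an theory. arXiv:2609.04295, 2026.
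\bibitem{Rosser} J.~B.~Rosser. Extensions of some theorems of G\"odel and Church. \emph{J. Symbolic Logic} 1 (1936), 87--91.
\bibitem{XiaoYang} Y.~Xiao and H.~Yang. Prescribed number fields in single degree Tur\'an spectra. arXiv:2611.41011, 2026.
\end{thebibliography}
\end{document}
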